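# Stability of the hyperbolic positive mass theorem without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$, $n\ge3$, be asymptotically hyperbolic with scalar curvature at least $-n(n-1)$ and small mass $m$. After removing a bounded region with boundary area $O(m^{(n-1)/(n-2)})$, we construct one global chart in which the metric components are uniformly close to the hyperbolic ones. The exponent is optimal. Measured Gromov–Hausdorff and intrinsic flat convergence to $\mathbb H^n$ about the centre of mass follow. No symmetry, graph, spin or uniform decay hypothesis is made. We also show that without excision the Sakovich–Sormani conjecture is false.

## 1. Results

Write $\mathbb H^n=(\mathbb R^n,b)$, where
$$b=\delta-\frac{(x\cdot dx)^2}{\langle x\rangle^2}=\frac{dr^2}{1+r^2}+r^2g_{S^{n-1}},\qquad x=r\vartheta,\qquad V=\langle x\rangle=\sqrt{1+r^2}.$$
Call a smooth, connected, oriented $(M^n,g)$, $n\ge3$, **admissible** if the following hold.

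* Outside a compact set, $M$ is identified with the exterior of a ball. There $e=g-b$ and its first two $b$-derivatives have $b$-norm $O(r^{-p})$ for some $p\in(n/2,n)$.
* $\sigma_g:=R_g+n(n-1)\ge0$, and $V\sigma_g$ is integrable on the end.
* $\partial M$ is empty, or is compact with mean curvature less than $n-1$ for the normal pointing into $M$. In particular, minimal boundary is allowed.

With $\omega=|S^{n-1}|$, the energy [CH] is
$$E=\frac1{2(n-1)\omega}\lim_{r\to\infty}\int_{S_r}\mathbb U(e)(\nu),\qquad \mathbb U(e)=V(\operatorname{div}e-d\operatorname{tr}e)+(\operatorname{tr}e)\,dV-e(\nabla V,\cdot).$$
When the energy–momentum vector is future timelike or zero, a hyperbolic isometry of the chart makes $E$ equal to the mass.

### Previous results

Sakovich and Sormani [SS] conjectured the following. If the mass tends to zero and there are no closed interior minimal hypersurfaces, then the tubular neighbourhoods $T_D(\Sigma_j)$ of constant mean curvature hypersurfaces of fixed area converge to a hyperbolic annulus, both in volume and in the intrinsic flat sense. They proved this in spherical symmetry.

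The other hyperbolic results known to me also need special structure:

* a metric that is conformally hyperbolic outside a fixed ball (Dahl–Gicquaud–Sakovich [DGS]);
* a smooth, uniformly controlled inverse mean curvature flow in dimension three (Allen [A]);
* a graph in $\mathbb H^{n+1}$ (Cabrera Pacheco [C], Cabrera Pacheco–Graf–Perales [CGP]).

For asymptotically flat manifolds, stability after excision was proved by Dong–Song [DS] for $n=3$ and by Wang–Zhang [WZ] for all $n$. Kazaras–Xu [KX] disproved the three-dimensional Euclidean version of the conjecture without excision.

### New results

The constants $c,C>0$ depend only on $n$.

**Theorem A.** Let $(M,g)$ be admissible with $E\le m$, where $0<\varepsilon\le c$ and $0<m\le c\varepsilon^2$. Put $\ell=(m/\varepsilon^2)^{1/(n-2)}$. There are a smooth closed domain $\Omega\subset\mathbb R^n$ and a smooth embedding $\Psi:\Omega\to\operatorname{int}M$ such that $\Omega$ and $U=\Psi(\Omega)$ have bounded complements, $\Psi(x)=x+o(|x|)$ at infinity, and the following hold.

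**(a)** $|\partial U|_g+|\partial\Omega|_\delta\le C\ell^{n-1}$ and $|\mathbb R^n\setminus\Omega|_\delta\le C\ell^n$.

**(b)** At every point of $\Omega$,
$$|\Psi^*g-b|_\delta\le C\varepsilon,\qquad \Big|\frac{\Psi^*dv_g}{dv_b}-1\Big|\le C\varepsilon .$$
In particular, $|\Psi^*g-b|_b\le C\varepsilon\langle x\rangle^2$.

**(c)** Any $x,y\in\Omega$ are joined in $\Omega$ by a translate of the segment $[x,y]$ together with two arcs of Euclidean length at most $C\ell$.

**(d)** If $u$ is a bounded harmonic function on $\operatorname{int}M$ that extends continuously to the sphere at infinity, then
$$\Big|\,n\int_\Omega \frac{u(\Psi(x))}{\langle x\rangle^{n+2}}\,dx-\int_{S^{n-1}}u\,\Big|\le C\Big(\varepsilon+\frac{\sqrt m}{\varepsilon}\Big)\sup|u| .$$

Every admissible manifold contains large, almost hyperbolic balls far out in its end. Part (d) rules out this trivial reading of (b). It is the mean value property of $\mathbb H^n$ at the origin, so it places our chart at the centre determined by the chart at infinity. This is the centre of mass when the momentum vanishes.

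The power of $m$ in the area bound is optimal. In the anti-de Sitter–Schwarzschild exterior, $\partial U$ encloses the horizon, whose area is asymptotic to $\omega(2m)^{(n-1)/(n-2)}$.

**Corollary B.** Let $(M_j^n,g_j)$ be admissible with $E_j\to0$. Apply Theorem A with $m_j=\max(E_j,1/j)$ and $\varepsilon_j=m_j^{1/4}$, and give $U_j$ its length metric $d_j$. Then $|\partial U_j|\to0$, and:

1. For every bounded sequence $x_j\in\Omega_j$, the spaces $(U_j,d_j,dv_{g_j},\Psi_j(x_j))$ converge to $\mathbb H^n$ in the pointed measured Gromov–Hausdorff sense.
2. For every bounded smooth domain $T\subset\mathbb H^n$, such as the annuli of [SS], the spaces $(\Psi_j(T\cap\Omega_j),d_j)$ converge to $(T,d_b)$ in volume and in the intrinsic flat sense.

**Theorem C.** For every $n\ge3$ there are admissible metrics $g_j$ on $\mathbb R^n$ with $E_j\to0$ and no closed minimal hypersurfaces, containing round constant mean curvature spheres $\Sigma_j$ of fixed area, such that $T_6(\Sigma_j)$ converges to the corresponding hyperbolic annulus neither in volume nor in the intrinsic flat sense.

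**Scope.** I do not prove convergence at base points that escape to infinity in the charts $\Psi_j$. The one deep input is the spacetime positive energy theorem, stated in §2. For non-spin manifolds with $n\ge8$, that theorem rests on the 2026 preprints [BW, HKLZ].

**Method and credit.** I use the capillary Jang equation of Schoen–Yau [SY] on a large compact domain, the boundary inequality of Liu–Yau [LY], and a Euclidean extension in the spirit of Shi–Tam [ST]. As in [BW], the capillary parameter stays positive and its error is shielded (compare [LUY, LLU]). Minimal graph coordinates and the barrier scheme of §4 come from [WZ], and the excision strategy comes from [DS]. Their theorems do not apply directly, because the Jang metric need not have nonnegative scalar curvature and because we need Hessian bounds.

The hyperbolic metric is recovered from a one-form $Y$ whose covariant derivative is close to the Jang metric. An induction over dyadic scales identifies $Y$ with the position field. Theorem C adapts the drawstrings of [LNN, KX].

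## 2. An energy inequality and two graph identities

The notation $O_\infty(r^k)$ means that every Euclidean derivative gains a factor $r^{-1}$.

**Positive energy theorem.** Let $(M^n,g)$ be complete, connected, oriented and without boundary, with one end, on which $g-\delta=O_\infty(r^{2-n})$ and $R_g=O_\infty(r^{2-2n})$. Suppose a compactly supported symmetric tensor $k$ satisfies
$$R_g+(\operatorname{tr}k)^2-|k|^2-2\,|\operatorname{div}(k-(\operatorname{tr}k)g)|\ge0. \tag{1}$$
Then the ADM energy of $g$ is nonnegative.

See [SY] for $n=3$, [E] for $n\le7$, [W] for spin manifolds, and [BW] or [HKLZ, Theorem 1.2] in general.

For a metric $g$, a one-form $X$ and a function $\kappa$, put
$$\mathcal R(g,X,\kappa)=R_g+2\operatorname{div}X-|X|^2+\tfrac12\kappa^2-2|d\kappa| .$$
Call $(g,X,\kappa)$ an *AF triple* if $g$ satisfies the assumptions in the first sentence of the theorem, $X=O_\infty(r^{1-n})$, $\operatorname{div}X=O_\infty(r^{2-2n})$, and $\kappa$ has compact support. Its mass is
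$$\mathfrak m(g,X)=\lim_{r\to\infty}\int_{S_r}(\partial_jg_{ij}-\partial_ig_{jj}+2X_i)\nu^i .$$

**Lemma 1.** Suppose an AF triple satisfies $\mathcal R\ge P\ge0$, with $P$ smooth and $O_\infty(r^{2-2n})$. Then there is a smooth $w>0$, tending to $1$ at infinity, with
$$\int\big(|dw|^2+Pw^2\big)\le C\,\mathfrak m(g,X).$$

*Proof.* Let $\alpha=\frac{2n-3}{2n-2}<1$ and consider
$$\tfrac4\alpha\Delta w=(P+|X|^2-2\operatorname{div}X)\,w,\qquad w\to1 .$$
Its quadratic form is
$$Q(w)=\int\Big[\big(\tfrac4\alpha-4\big)|dw|^2+|2\,dw+wX|^2+Pw^2\Big].$$
The operator has index zero on the usual decaying weighted spaces, and $Q$ shows that it is injective. Hence a solution $w=1+O_\infty(r^{2-n})$ exists. Testing with $\min(w,0)$ and applying the strong maximum principle gives $w>0$.

Put $\psi=\frac2\alpha\log w$, $\tilde g=e^{2\psi/(n-1)}g$ and $\tilde k=\frac{\kappa}{n-1}e^{-\psi/(n-1)}\tilde g$. The left side of (1) for $(\tilde g,\tilde k)$, multiplied by $e^{2\psi/(n-1)}$, is
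$$R_g-2\Delta\psi-\tfrac{n-2}{n-1}|d\psi|^2+\tfrac n{n-1}\kappa^2-2\big|d\kappa-\tfrac{\kappa}{n-1}d\psi\big| .$$
Since $2|\kappa||d\psi|\le2\kappa^2+\frac12|d\psi|^2$, this is at least
$$R_g-\tfrac4\alpha\tfrac{\Delta w}{w}+\tfrac12\kappa^2-2|d\kappa|=\mathcal R-P\ge0 .$$
The positive energy theorem and integration by parts now give
$$0\le\mathfrak m(\tilde g,0)=\mathfrak m(g,0)-\tfrac4\alpha\lim\int_{S_r}\partial_\nu w=\mathfrak m(g,X)-Q(w).\qquad\square$$

For a function $f$ on a Riemannian manifold, write
$$W=\sqrt{1+|df|_g^2},\quad Z=\frac{\nabla f}W,\quad \bar g=g+df^2,\quad h=\frac{\nabla^2f}W,\quad H=\operatorname{div}Z .$$
Then $\bar g^{-1}=g^{-1}-Z\otimes Z$, $dv_{\bar g}=W\,dv_g$, $\bar\nabla^2f=h/W$ and $\nabla_ZZ=\bar\nabla\log W$. In (2)–(6), norms refer to $\bar g$. The Jacobi and Gauss equations of the graph give
$$\bar\Delta\log W=|d\log W|^2+|h|^2+\operatorname{Ric}(Z,Z)+Z(H), \tag{2}$$
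$$R_{\bar g}=R_g+H^2+|h|^2+2Z(H)+2|d\log W|^2-2\bar\Delta\log W. \tag{3}$$

**Weighted minimal graphs.** Suppose $H=X(Z)$. Then $|X|^2_g=|X|^2+H^2$ and
$$\overline{\operatorname{div}}X=\operatorname{div}X-Z(H)-H^2+\langle X,d\log W\rangle_{\bar g}.$$
Substituting in (3) gives
$$\mathcal R(\bar g,X+d\log W,\kappa)\ge\mathcal R(g,X,\kappa)+|h|^2+|d\log W|^2, \tag{4}$$
with equality where $d\kappa=0$.

**Jang graphs.** For arbitrary $f$, put
$$S=h-g,\qquad q=S(Z,\cdot)=d\log W-\frac{df}W,\qquad \Theta=\mathcal Jf:=\operatorname{tr}_{\bar g}S=H+|Z|_g^2-n .$$
With $t=W^{-2}$ we have $H=n-1+t+\Theta$ and
$$\begin{aligned}|h|^2&=|S|^2+2\Theta-2t\,q(Z)+n-1+t^2,\\ Z(H)&=Z(\Theta)-2t\,(q(Z)+1-t),\\ |d\log W|^2-\bar\Delta\log W&=|q|^2-\overline{\operatorname{div}}\,q-tH+3t\,q(Z)+2t(1-t).\end{aligned}$$
So (3) becomes the Schoen–Yau identity
$$\mathcal R(\bar g,q,0)=\sigma_g+|S|^2+|q|^2+\Theta^2+2n\Theta+2Z(\Theta). \tag{5}$$
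The one-form $Y_0=W\,df$ satisfies
$$1+|Y_0|^2=W^2,\qquad g=\bar g-W^{-2}Y_0\otimes Y_0,\qquad \bar\nabla Y_0=\bar g+S+q\otimes Y_0. \tag{6}$$
In the model case $g=b$, $f=V$, we get $\bar g=\delta$ and $Y_0=r\,dr$.

## 3. The Jang reduction

Given a metric $\hat g$ and a one-form $Y$, write
$$\langle Y\rangle=(1+|Y|^2_{\hat g})^{1/2},\qquad g_Y=\hat g-\langle Y\rangle^{-2}Y\otimes Y.$$

**Proposition 2.** Let $(M,g)$ be admissible with $E\le m$ and $m>0$. There are a manifold $\hat M\supset M$ with $N_0=\hat M\setminus\operatorname{int}M$ compact, an AF triple $(\hat g,X,\kappa)$ on $\hat M$, a smooth compactly supported $P\ge0$, and a locally Lipschitz one-form $Y$ such that:

1. For large $r$, we have $\hat g=\delta$, $Y=r\,dr$ and $X=(B(\vartheta)r^{1-n}-B_1r^{3-2n})\,dr$, with $B$ smooth and $B_1$ constant.
2. $\mathcal R(\hat g,X,\kappa)\ge P$, $\mathfrak m(\hat g,X)\le Cm$, and $\kappa\ge1$ on $N_0$.
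3. $|d\kappa|^2_{\hat g}+\langle Y\rangle^{-2}|\hat\nabla Y-\hat g|^2_{\hat g}\le CP+P_1$, where $P_1\ge0$ and $\int P_1\,dv_{\hat g}\le m$.
4. On $M$, we have $|g_Y-g|_g\le m$ and $\int_M\langle Y\rangle^{-1}|g_Y-g|_g^2\,dv_g\le m$.

*Proof.* We choose $\lambda$ large, then $\rho$ large, then $\tau>0$ small, and finally some thin collars. The symbol $o(1)$ denotes a quantity that these choices make arbitrarily small. Implied constants may depend on $(M,g)$. Those in $O_\lambda$ may also depend on $\lambda$, but not on later choices.

**Step 1: a round boundary.** Let $g_1=b+\chi(r/\lambda)e$ on the end and $g_1=g$ inside, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The function $\xi=\sigma_{g_1}-\chi\sigma_g$ is supported in $\{\lambda\le r\le2\lambda\}$ and is $O(\lambda^{-p})$. Integrating the expansion $V\sigma_{g_1}=\operatorname{div}_b\mathbb U(\chi e)+O(r^{1-2p})$ of [CH] over this annulus gives
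$$\int V\xi=-2(n-1)\omega E+o(1).$$

Let $N\subset M$ be the compact region inside $S_\rho$, and put $a_n=\frac{4(n-1)}{n-2}$. Solve
$$a_n(n-\Delta_{g_1})v+\xi(1+v)=\rho^{-n-2}\ \text{ in }N,\qquad v|_{\partial N}=0 .$$
The maximum principle gives $v=O(\lambda^{-p})$, and testing with $v$ gives $\|v\|_{L^2}=o(1)$. Since $(n-\Delta_b)V^{-n}=n(n+1)V^{-n-2}$, comparison and elliptic estimates give
$$|v|+|dv|=O_\lambda(r^{-n})\qquad(3\lambda\le r\le\rho).$$

Put $g'=(1+v)^{4/(n-2)}g_1$. By convexity of $s\mapsto s^{(n+2)/(n-2)}$,
$$(1+v)^{\frac{n+2}{n-2}}\sigma_{g'}\ge a_n(n-\Delta_{g_1})v+\xi(1+v)>0 .$$
Moreover $g'-g=o(1)$ in $L^\infty\cap L^2(N)$, and in $C^1$ near $\partial M$. So the strict boundary inequality persists.

Let $\tilde V$ be $V$ times a fixed cutoff that is supported in the end and equals $1$ near infinity. Green's formula gives
$$a_n\int_{S_\rho}V\partial_\nu v=\int_N\tilde V\big(\xi(1+v)-\rho^{-n-2}\big)+a_n\int_Nv\,(n-\Delta_{g_1})\tilde V=-2(n-1)\omega E+o(1),$$
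because the terms containing $v$ are $O(\lambda^{n-2p})$.

In $g'$ the sphere $S_\rho$ is round of radius $\rho$, with mean curvature $H_\rho=(n-1)V/\rho+\frac{a_n}2\partial_\nu v$. Hence
$$\sqrt{H_\rho^2-(n-1)^2}=\frac{n-1}\rho+\frac{a_n}2V\partial_\nu v+O_\lambda(\rho^{3-2n})=:\frac{n-1}\rho-B_0(\vartheta)\rho^{1-n}, \tag{7}$$
where $B_0=O_\lambda(1)$ and $\int_{S^{n-1}}B_0=(n-1)\omega E+o(1)$.

If $\partial M\neq\emptyset$, attach along it a second copy of $N$ whose outer sphere is capped by a ball. Call the added piece $N_0$ and extend $g'$ smoothly over it. Otherwise let $N_0=\emptyset$. Put $\hat M=M\cup N_0$. It is oriented, and it is spin if $M$ is.

**Step 2: the Jang equation.** Let $d$ be the signed $g'$-distance to $\partial M$, positive in $M$. Choose $d_0>0$ and $0<c_0<(n-1)/3$ so that $d$ is smooth and $\Delta d\le n-1-3c_0$ on $\{|d|\le d_0\}$. Choose a smooth $\Lambda\ge0$ supported in $N_0$, with $\Lambda\ge4/d_0$ on $\{-d_0\le d\le-d_0/2\}$. If $\partial M=\emptyset$, take $\Lambda=0$ and $c_0=1/2$. Using the metric $g'$, we solve
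$$\mathcal Jf=\tau f+\Lambda\ \text{ on }N\cup N_0,\qquad f|_{S_\rho}=0. \tag{8}$$

*Radial barriers.* Write $r=\sinh s$. For a function $f(s)$ put $k=f'/\sqrt{1+f'^2}$. If $k'$ is bounded, then on $\{r\ge3\lambda\}$
$$\mathcal Jf=k'+(n-1)k\coth s+k^2-n+O_\lambda(e^{-ns}).$$
Let $\gamma=n-\frac14$ and $k_\pm=\tanh s\pm Ae^{-\gamma s}$, and let $f_\pm$ be the corresponding functions vanishing on $S_\rho$. We use $f_+$ beyond the last root $s_+$ of $k_+=1$, and $f_-$ beyond the root $s_-$ of $k_-=0$. On these ranges $Ae^{-\gamma s}\le1$, and
$$\mathcal Jf_\pm=\pm Ae^{-\gamma s}\big[(n-1)\coth s+2\tanh s-\gamma\pm Ae^{-\gamma s}\big]+O_\lambda(e^{-ns}).$$
The bracket is at least $1/4$. For a large $A$ independent of $\rho$, we therefore have $\sinh s_\pm>3\lambda$ and $\mathcal Jf_+>0>\mathcal Jf_-$.

*Existence.* Consider $H=t(n-|Z|^2+\Lambda)+\tau f$, $0\le t\le1$, with zero boundary values. The maximum principle gives $-(n+\sup\Lambda)/\tau\le f\le0$. So $\mathcal Jf\le0$ on $N$, and $f_+-f$ has no interior maximum. It has no maximum at $s_+$ either, since $f_+'=+\infty$ there. Thus $f_+\le f\le0$, which bounds $df$ on $S_\rho$.

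At an interior maximum of $W$, equation (2) bounds $Z(H)=\tau|df|^2/W+tZ(\Lambda)$ from above, and hence bounds $W$. The continuity method and standard quasilinear estimates [GT] now solve (8).

*The slope on $S_\rho$.* Extend $f_-$ by a constant inside $s_-$. For small $\tau$, both pieces satisfy $\mathcal Jf_-<\tau f_-+\Lambda$. Near $s_-$ the smooth continuation of the outer piece lies above the constant, so the comparison argument also applies at the junction. Thus $f\le f_-$. It follows that $k_-\le g'(Z,\nu)\le k_+$ on $S_\rho$, and therefore
$$\partial_\nu f>0,\qquad |\langle\rho\rangle/W-1|\le\eta\quad\text{on }S_\rho,\qquad\text{where }0<\eta=O_\lambda(\rho^{9/4-n}). \tag{9}$$
Note that $\eta^2\rho^{n-2}=O_\lambda(\rho^{5/2-n})=o(1)$.

*The height on $N_0$.* Take $\phi(d)$ with $\phi(d_0)=0$ and $\phi'=c_0/(\tau d_0)$ on $[-d_0/2,d_0]$. On $[-d_0,-d_0/2]$, let $k=\phi'/\sqrt{1+\phi'^2}$ vanish near $-d_0$ and satisfy $0\le k'\le4/d_0$. Extend $\phi$ by a constant over the rest of $N_0$. Then
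$$\mathcal J\phi\le\Lambda-3c_0<\tau\phi+\Lambda .$$
Comparison gives $f\le\phi$, so $\tau f\le-c_0$ on $N_0$.

**Step 3: shielding.** Let $\bar g=g'+df^2$, $\sigma_0=\min_N\sigma_{g'}>0$ and $\theta_0=\min(c_0/2,\sigma_0/4n)$. The set $\{\tau f\ge-\theta_0\}$ lies in $N$. On it $\Theta=\tau f$ and $Z(\Theta)\ge0$, so (5) gives
$$\mathcal R(\bar g,q,0)\ge|S|^2+|q|^2+\sigma_0/2 .$$
Everywhere, $\Theta^2+2n\Theta\ge-n^2$ and $Z(\Theta)\ge-|d\Lambda|_{g'}$. Hence $\mathcal R(\bar g,q,0)\ge|S|^2+|q|^2-K$, with $K\ge0$ independent of $\tau$.

Fix a smooth function $\kappa_0$ that vanishes near $0$ and equals $\sqrt{2(K+\sigma_0)+1}$ on $(-\infty,-\theta_0]$. Put $\kappa=\kappa_0(\tau f)$. Since $|df|_{\bar g}\le1$, we have $|d\kappa|_{\bar g}\le\tau\sup|\kappa_0'|$. For small $\tau$, therefore,
$$\mathcal R(\bar g,q,\kappa)>P_0:=|S|^2+|q|^2+|d\kappa|^2 .$$
Also $\kappa\ge1$ on $N_0$, and $\kappa=0$ near $S_\rho$. Now fix $\tau$.

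**Step 4: attaching a Euclidean end.** On $S_\rho$ we have $f=\Theta=0$. There the $\bar g$-normal is $\bar\nu=\nu/W$, the mean curvature is $\bar H=H_\rho/W$, and
$$q(\bar\nu)=\partial_\nu f\;S(\bar\nu,\bar\nu)=\partial_\nu f\,\big(n-1-H_\rho\,\partial_\nu f/W\big).$$
Since $W^2-(\partial_\nu f)^2=1$,
$$\bar H-q(\bar\nu)=WH_\rho-(n-1)\partial_\nu f\ge\sqrt{H_\rho^2-(n-1)^2}. \tag{10}$$

On $\{r\ge\rho\}$ use the metric $\delta$ and the form
$$X_+=r^{1-n}\big(B_0+B_1(\rho^{2-n}-r^{2-n})\big)\,dr,\qquad B_1=(1+\sup|B_0|)^2 .$$
Here $\operatorname{div}X_+=(n-2)B_1r^{2-2n}$. So for large $\rho$,
$$\mathcal R(\delta,X_+,0)>0,\qquad \mathfrak m(\delta,X_+)=2(n-1)\omega E+o(1)\le Cm .$$

By (9), $\bar\nu=(1+O(\eta))\partial_r$. Pull back $g'$ and $f$ by a diffeomorphism that fixes $S_\rho$, is supported in an arbitrarily thin collar, and changes $g'$ by a relative error $O(\eta)$. In this way we may assume $\bar g=dr^2+\gamma_r$ near $S_\rho$, with $\gamma_\rho=\rho^2g_{S^{n-1}}$. Put
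$$\mathfrak h_-=\bar H_{S_r}-q(\partial_r),\qquad \mathfrak h_+=\tfrac{n-1}r-X_+(\partial_r).$$
By (7) and (10), $\mathfrak h_-\ge\mathfrak h_+$ at $r=\rho$.

Let $\chi_t(r)$ decrease smoothly from $1$ to $0$ within $[\rho-t,\rho]$, with $|\chi_t'|\le2/t$. On this collar set
$$\hat g=dr^2+\chi_t\gamma_r+(1-\chi_t)r^2g_{S^{n-1}},\qquad \mathfrak h=\chi_t\mathfrak h_-+(1-\chi_t)\mathfrak h_+ .$$
Define $X$ there by taking its tangential part from $\chi_tq$ and setting $X(\partial_r)=\hat H_{S_r}-\mathfrak h$. This joins $(\bar g,q)$ smoothly to $(\delta,X_+)$.

In the rest of this step, implied constants may depend on all earlier choices, but not on $t$. The first derivatives of $\hat g$, its tangential second derivatives, $X$, and the tangential derivatives of $X$ are bounded. The Gauss and Riccati equations therefore give $\mathcal R=-2\partial_r\mathfrak h+O(1)$ on the collar. Since $\partial_r\mathfrak h=\chi_t'(\mathfrak h_--\mathfrak h_+)+O(1)$ is bounded above, $\mathcal R$ is bounded below there.

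Now add $\beta(r)\,dr$ to $X$, which changes $\mathcal R$ by $2\beta'+O(|\beta|)$. Choose $\beta$ supported in a fixed collar of $S_\rho$, with $\beta=O(t)$, with $\beta'$ a large fixed constant on $[\rho-t,\rho]$, and with $\beta'\ge-O(t)$ elsewhere. The inequalities on both sides were strict. So for small $t$ we obtain $\mathcal R\ge P:=\chi_tP_0$ everywhere. This proves 1 and 2, apart from the statement about $Y$.

**Step 5: the form $Y$.** On $S_\rho$ we have $Y_0=\sqrt{W^2-1}\,dr$, and we must match this with $\rho\,dr$. On $N\cup N_0$ put
$$j=\frac{f+\langle\rho\rangle}{W},\qquad G=\{\rho/2<W<2\rho,\ |j-1|<2\eta\}.$$
On $G$ we have $f\ge-\langle\rho\rangle$. Since $\tau$ is small, $G\subset N$, and so $\operatorname{vol}_{\bar g}G\le2\rho\operatorname{vol}_{g'}N=O(\rho^n)$. Define
$$\phi=\chi_1\Big(\frac W\rho\Big)\,\chi_2\Big(\frac{j-1}\eta\Big)\Bigg(\sqrt{\frac{j^2W^2-1}{W^2-1}}-1\Bigg).$$
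Here $\chi_1$ is supported in $(1/2,2)$ and equals $1$ near $1$, while $\chi_2$ is supported in $(-2,2)$ and equals $1$ on $[-1,1]$. From $d\log W=q+df/W$ and $dj=(1-j)\,df/W-jq$ we get
$$|\phi|\le C\eta\,1_G,\qquad |d\phi|_{\bar g}\le C(|q|+\eta/\rho)\,1_G .$$

Set $Y=(1+\phi)Y_0$ inside $S_\rho$ and $Y=r\,dr$ outside. By (9), $Y$ is continuous. By (6), off the collar $[\rho-t,\rho]$,
$$\langle Y\rangle^{-2}|\hat\nabla Y-\hat g|^2\le CP+C\eta^2\rho^{-2}1_G .$$
The last term has integral $O(\eta^2\rho^{n-2})=o(1)$. On the collar, the left side is bounded independently of $t$. This proves 3.

Finally, $g_Y=b$ outside $S_\rho$, and $g_Y=g'$ on $N$ except on $G$ and the collars. On these sets the relative error is $O(\eta)$, once $t$ is small. The collars have arbitrarily small volume, and $\int_G\eta^2\langle Y\rangle^{-1}dv_g=O(\eta^2\rho^{n-2})$. Together with Step 1 and $g-b\in L^2$, this proves 4. $\square$

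## 4. Coordinates from weighted minimal graphs

**Lemma 3.** There is $a=a(n)\in(0,1)$ such that, for each $i\le n$, the equation $H=X(Z)$ on $(\hat M,\hat g)$ has a smooth solution $u_i$ with $du_i-a\,dx^i=O_\infty(r^{2-n})$. After a linear change of coordinates, $(\hat g+du_i^2,\,X+d\log W_i,\,\kappa)$ is an AF triple of mass $\sqrt{1+a^2}\,\mathfrak m(\hat g,X)$.

*Proof.* The equation is $\mathcal Qu:=\bar g^{jk}\hat\nabla_{jk}u-\langle X,du\rangle_{\hat g}=0$, where now $\bar g=\hat g+du^2$.

*Gradient estimate (Korevaar's method [K]).* Let
$$\mathcal L=\bar\Delta-\langle X,d\,\cdot\rangle_{\bar g}=\bar g^{jk}\hat\nabla_{jk}-\langle X,d\,\cdot\rangle_{\hat g}.$$
Then $\mathcal Lu=0$, and (2) gives
$$\mathcal LW^{-1}=-\big(|h|^2+(\operatorname{Ric}+\hat\nabla X)(Z,Z)\big)W^{-1}\le K_0W^{-1}.$$
Take a cutoff $\chi$ and a bound $L>0$ for $|u|$ on its support, and put $\phi=\chi-\frac12+\frac u{4L}$. At a positive interior maximum of $(e^{K\phi}-1)W$ we have $\mathcal Le^{K\phi}\le K_0(e^{K\phi}-1)$. Hence
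$$K^2|d\phi|_{\bar g}^2\le K|\mathcal L\chi|+K_0 .$$
Now $|\mathcal L\chi|$ is bounded independently of $u$, and $|d\phi|_{\bar g}\ge1/(8L)$ when $W$ is large. For large $K$ this bounds $W$ at the maximum, and therefore on $\{\chi=1\}$. Taking $\chi\equiv1$ reduces the global gradient estimate to the boundary one.

Large spheres $S_R$ have mean curvature greater than $|X|$. So adding $\pm K(R-r)$ to smooth boundary data gives boundary barriers for large $K$. By the Leray–Schauder method [GT], the Dirichlet problem inside $S_R$ is solvable.

*Height estimate.* Choose $v_0$ with
$$\Big(\Delta-\frac{a^2}{1+a^2}\partial_i^2\Big)v_0=B(\vartheta)\vartheta^ir^{1-n},\qquad dv_0=O_\infty(r^{2-n}).$$
After a linear change of variables this amounts to inverting $\Delta_{S^{n-1}}+3-n$, with a logarithmic term allowed when $n=3$.

Put $\psi=Ar_0(r_0/r)^{n-5/2}$ and $u_\pm=a(x^i+v_0\pm\psi)$. Fix $A=A(n)$ with $A-2>2^{5/2-n}A+4$. We have $\Delta\psi=-\frac12(n-\frac52)\psi/r^2$, and on $\{r\ge r_0\}$
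$$a^{-1}\mathcal Qu_\pm=\pm\bar g^{jk}\partial_{jk}\psi+O(r^{3-2n}+r^{-n}\psi).$$
Choose $a(n)$ small and then $r_0$ large. Then $\mathcal Qu_+<0<\mathcal Qu_-$ and $|x^i+v_0|\le2r$ on $\{r\ge r_0\}$. The choice of $A$ gives
$$\max_{S_{2r_0}}u_+<t_0:=\min_{S_{r_0}}u_+ .$$

Let $u$ solve the Dirichlet problem with data $a(x^i+v_0)$ on $S_R$, and let $t$ be its maximum inside $S_{r_0}$. Comparison gives $u\le u_++(t-t_0)_+$ outside $S_{r_0}$. The maximum principle then gives
$$t\le\max_{S_{2r_0}}u<t_0+(t-t_0)_+ .$$
This forces $t<t_0$, and so $u\le u_+$. The lower bounds are symmetric.

Let $R\to\infty$. The gradient estimate gives an entire solution with $u-a(x^i+v_0)=O(r^{5/2-n})$. On rescaled annuli, the same estimate makes the equation uniformly elliptic with uniformly smooth coefficients. The difference $u-a(x^i+v_0)$ solves a linear equation with right side $O_\infty(r^{1-n})$. Schauder estimates give $du-a\,dx^i=O_\infty(r^{2-n})$.

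*Mass.* On the flat end, $R_{\bar g}=H^2-|h|^2=O_\infty(r^{2-2n})$. Equality in (4) gives the same decay for $\overline{\operatorname{div}}(X+d\log W)$.

Write $u=ax^i+v$. Then $\bar g$ is the constant metric $\delta+a^2(dx^i)^2$, plus a Lie derivative of that metric, plus $dv^2$. The Lie derivative has zero ADM flux, and $dv^2$ contributes $O(r^{2-n})$. So the ADM term vanishes.

The $\bar g$-flux of $X+d\log W$ equals the Euclidean flux of $W(X+\nabla_ZZ-HZ)$. With $Z_\infty=\lim Z$,
$$(\nabla_ZZ-HZ)^j=\partial_k(Z_\infty^kZ^j-Z_\infty^jZ^k)+O(r^{3-2n}),$$
and the first term has zero flux through closed hypersurfaces. Since $W\to\sqrt{1+a^2}$, the mass formula follows. $\square$

## 5. Proof of Theorem A

Put $\mu=m/\varepsilon^2=\ell^{n-2}\le c$.

### 5.1 A chart off a set of small capacity

Let $\Phi=a^{-1}(u_1,\dots,u_n):\hat M\to\mathbb R^n$. It is proper, and every point near infinity has exactly one preimage. By (4), Lemma 1 applies to the $i$-th graph with potential $P+|h_i|^2$ and gives a function $w_i$. Define
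$$F=\big|(\langle d\Phi^i,d\Phi^j\rangle_{\hat g})_{ij}-I\big|+\sum_i|w_i-1|+|\kappa| .$$
Then $F\to0$ at infinity. On $\{F<1/2\}$, the graph metrics are uniformly comparable with $\hat g$, each $w_i\ge1/2$, and $\Phi$ is a local diffeomorphism. Lemma 1 and Proposition 2 therefore give
$$\int_{\{F<1/2\}}\Big(|dF|^2+|\hat\nabla^2\Phi|^2+\langle Y\rangle^{-2}|\hat\nabla Y-\hat g|^2\Big)dv_{\hat g}\le Cm. \tag{11}$$

For $x\in\mathbb R^n$, let $\theta_1(x)\ge\theta_2(x)$ be the two largest values of $(1-F/\varepsilon)_+$ on $\Phi^{-1}(x)$, counted with multiplicity and padded with zeros. By properness, over a small neighbourhood of $x$ the set $\{F\le\varepsilon\}$ is covered by finitely many disjoint sheets. Hence $\theta_1,\theta_2$ are locally Lipschitz. The area formula and (11) bound their Dirichlet energies by $C\mu$.

Put $\zeta=\min\{1,2(\theta_1-\theta_2)\}$. Then $\zeta=1$ near infinity and $\int|d\zeta|^2\le C\mu$. Where $\zeta(x)>0$, the largest value is attained at a unique point $\Psi(x)$, and $\Psi$ locally follows one sheet. Thus $\Psi:\{\zeta>0\}\to\hat M$ is a smooth embedding with
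$$\Phi\circ\Psi=\mathrm{id},\qquad|\Psi^*\hat g-\delta|\le C\varepsilon .$$
Its image lies in $\operatorname{int}M$, because $\kappa\ge1$ on $N_0$.

On $\{\zeta>0\}$ define $y^i=\langle Y,d\Phi^i\rangle_{\hat g}\circ\Psi$ and $z=x-y$. Differentiating $y$ and using (11) gives
$$\int_{\{\zeta>0\}}\langle y\rangle^{-2}|dz|^2\,dx\le Cm. \tag{12}$$
Also $z=o(|x|)$ at infinity.

### 5.2 Finding the centre

**Lemma 4.** After translating $\Phi$, there is a smooth compactly supported $\varphi\ge0$ on $\mathbb R^n$ with $\int|d\varphi|^2\le C\mu$ such that
$$\zeta>0\quad\text{and}\quad|y-x|\le C\varepsilon\langle x\rangle\qquad\text{on }\{\varphi<1\}.$$

*Proof.* Let $\mathcal D=|d\zeta|^2+\varepsilon^{-2}\langle y\rangle^{-2}|dz|^2$ on $\{\zeta>0\}$, and $\mathcal D=0$ elsewhere. By (12), $\int\mathcal D\le C\mu$. For integers $k\ge0$ and $p\in\mathbb R^n$ put
$$\theta_{k,p}=\min\Big\{\zeta,\Big(2-\frac{|z-p|}{\varepsilon2^k}\Big)_+\Big\},$$
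extended by zero where $\zeta=0$. This function is locally Lipschitz. At points of $B(p,2^{k+2})$ where it is positive, $\langle y\rangle\le C2^k$. Hence
$$|d\theta_{k,p}|^2\le C\mathcal D\quad\text{on }B(p,2^{k+2}).$$

Call $p$ *$k$-good* if $|\{\theta_{k,p}\ge\frac12\}\cap B(p,2^k)|\ge c_12^{kn}$, where $c_1(n)$ is fixed below. For such $p$, the Poincaré inequality for $(\frac12-\theta_{k,p})_+$ gives
$$\big|\{\theta_{k,p}<\tfrac14\}\cap B(p,2^{k+2})\big|\le C\mu\,4^k. \tag{13}$$
The Sobolev inequality gives $|\{\zeta<\frac12\}|\le C\mu^{n/(n-2)}$. So for small $\mu$, on at least half of $B(p,2^{k-2})$ we have both $\zeta\ge\frac12$ and $|z-p|<2\varepsilon2^k$.

Cover $B(p,2\varepsilon2^k)$ by $N_n$ balls of radius $\varepsilon2^{k-1}$ centred in it, where $N_n$ depends only on $n$. If $k\ge1$, the pigeonhole principle shows that one of the centres $p'$ is $(k-1)$-good, provided $c_1=|B(0,1)|\,2^{-n-1}/N_n$. Here we used $B(p,2^{k-2})\subset B(p',2^{k-1})$, which holds for $\varepsilon\le1/8$.

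The origin is $k$-good for all large $k$, since $z=o(|x|)$. Descending in $k$, we obtain $k$-good points $p_k$ for all $k\ge0$, eventually constant, with $|p_k-p_0|\le4\varepsilon2^k$. Translate so that $p_0=0$.

Let $A_0=B(0,2)$ and $A_k=\{2^{k-1}<|x|<2^{k+1}\}$ for $k\ge1$. Put $\varphi_k=(1-4\theta_{k,p_k})_+$. By (13), $\varphi_k$ vanishes on at least half of $A_k$. Hence
$$\int_{A_k}\big(|d\varphi_k|^2+4^{-k}\varphi_k^2\big)\le C\int_{A_k}\mathcal D .$$
For large $k$, $\varphi_k$ vanishes on all of $A_k$.

Take a partition of unity $\chi_k$ subordinate to the $A_k$, with $|d\chi_k|\le C2^{-k}$. Then $\tilde\varphi=\sum\chi_k\varphi_k$ has compact support and energy at most $C\mu$. If $\tilde\varphi(x)<1$, then $\theta_{k,p_k}(x)>0$ for some $k$ with $x\in A_k$. Therefore $\zeta(x)>0$ and $|z(x)|\le6\varepsilon2^k\le12\varepsilon\langle x\rangle$. Let $\varphi$ be a sufficiently fine mollification of $2\tilde\varphi$. $\square$

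On $\{\varphi<1\}$ we now have
$$\langle Y\rangle=(1+O(\varepsilon))\langle x\rangle,\qquad \Big|\frac{\Psi^*Y}{\langle Y\rangle}-\frac{x\cdot dx}{\langle x\rangle}\Big|_\delta\le C\varepsilon .$$
Since $dv_{g_Y}=\langle Y\rangle^{-1}dv_{\hat g}$, both estimates in (b) hold for $g_Y$. By part 4 of Proposition 2, they hold for $g$. Thus **(b)** holds on all of $\{\varphi<1\}$.

### 5.3 Excision

The Sobolev inequality gives $|\{\varphi\ge\frac14\}|\le C\ell^n$. By coarea and Cauchy–Schwarz, there is a regular value $t\in(\frac14,\frac12)$ such that $K_0=\{\varphi\ge t\}$ satisfies
$$|\partial K_0|\le C(\ell^n\mu)^{1/2}=C\ell^{n-1}.$$
We enlarge $K_0$ to control the length metric.

Take a uniformly random translate of the cubical grid of side $s=C_1\ell$, and let $\Gamma$ be its one-skeleton. Every hyperplane projection of $K_0$ has measure at most $|\partial K_0|$. So $\Gamma$ meets $K_0$ with probability at most $n|\partial K_0|s^{1-n}$, which is at most $\frac14$ for large $C_1(n)$.

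Consider the points whose segment to the lower corner of their grid cube meets $K_0$. Their expected volume is at most $|K_0|+\sqrt n\,s|\partial K_0|$. We may therefore fix a grid for which $\Gamma\cap K_0=\emptyset$ and this volume is at most $C\ell^n$.

Let $d\in[0,\infty]$ be the length distance to $\Gamma$ in $\mathbb R^n\setminus K_0$. Then $\{d>\sqrt n\,s\}$ is bounded and has volume at most $C\ell^n$. By coarea, some $t'\in(\sqrt n\,s,2\sqrt n\,s)$ satisfies $\mathcal H^{n-1}\{d=t'\}\le C\ell^{n-1}$. The compact set $K_1=K_0\cup\{d\ge t'\}$ misses $\Gamma$, and $\mathcal H^{n-1}(\partial K_1)\le C\ell^{n-1}$.

Cover $\partial K_1$ efficiently by finitely many small balls and smooth their union with $K_1$. This gives a bounded smooth open set $O\supset K_1$, with closure disjoint from $\Gamma$ and $|\partial O|\le C\ell^{n-1}$.

Choose finitely many points outside $\bar O$ that are $\ell$-dense, for the length metric of $\mathbb R^n\setminus O$, in the part of that set within Euclidean distance $t'$ of $O$. Join each of them to $\Gamma$ by a generic arc in $\{d<t'\}$ of length less than $t'$. Add thin tubes around these arcs to $\mathbb R^n\setminus O$ and round the corners. Since $n\ge3$, this adds arbitrarily little boundary area.

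Call the resulting closed domain $\Omega$. It lies in $\{\varphi<\frac12\}$ and contains $\Gamma$. Each of its points is joined to $\Gamma$ within $\Omega$ by a path of length at most $C\ell$. The isoperimetric inequality and $\Psi^*g\le2\delta$ give **(a)**.

Given $x,y\in\Omega$, the projection of $\mathbb R^n\setminus\Omega$ along $y-x$ has measure at most $C\ell^{n-1}$. Hence $[x+v,y+v]\subset\Omega$ for some $|v|\le C\ell$. Joining $x$ to $x+v$ and $y$ to $y+v$ through $\Gamma$ proves **(c)**.

### 5.4 The mean value property

Assume $|u|\le1$. Let $\chi=\min\{1,(3-4\varphi)_+\}\circ\Psi^{-1}$, extended by zero to $M$. It is Lipschitz and equals $1$ on $U$.

In this subsection, $W=\langle Y\rangle$ and $Z$ is the vector field $\hat g$-dual to $Y$. Unmarked norms, divergences and integrals refer to $g_Y$. Put $A=|\hat\nabla Y-\hat g|_{\hat g}$. We have $g_Y(Z,\cdot)=W^{-2}Y$, and $|\xi|\le W|\xi|_{\hat g}$ for one-forms $\xi$. Direct differentiation gives
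$$|Z|\le1,\qquad|\nabla\log W-Z|\le A,\qquad \operatorname{div}(W^{1-n}Z)=nW^{-n-1}+O(W^{1-n}A). \tag{14}$$

Let $\mathcal E=|d\chi|+\chi A+\chi|g-g_Y|$. By (11), Lemma 4 and part 4 of Proposition 2,
$$\int W^{-1}\mathcal E^2\le C\mu,\qquad \int\chi^2W^{-n}\le C\int_{\mathbb R^n}\langle x\rangle^{-n-1}dx\le C .$$
Interior estimates and continuity at infinity give $|du|\to0$ at infinity. Caccioppoli's inequality and (14) then give
$$\int\chi^2W^{-n}|du|^2\le C\int|d(\chi W^{-n/2})|^2\le C .$$
Since $2n-3\ge n$, Cauchy–Schwarz yields
$$\int W^{1-n}\,\mathcal E\,\chi\,(1+|du|)\le C\sqrt\mu. \tag{15}$$

Test $\Delta_gu=0$ with $\chi^2W^{1-n}$. The boundary term at infinity vanishes, so (14) and (15) give
$$\int\chi^2W^{1-n}Z(u)=O(\sqrt\mu).$$
The flux of $\chi^2uW^{1-n}Z$ at infinity is $\int_{S^{n-1}}u$. Integrating its divergence and using the same estimates gives
$$\int_{S^{n-1}}u=n\int\chi^2u\,W^{-n-1}+O(\sqrt\mu).$$
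In the chart, $W^{-n-1}dv_{g_Y}=(1+O(\varepsilon))\langle x\rangle^{-n-2}dx$. Since $|\mathbb R^n\setminus\Omega|\le C\ell^n\le C\sqrt\mu$, this proves **(d)** and completes the proof of Theorem A. $\square$

## 6. Proof of Corollary B

Here $\varepsilon_j,\ell_j\to0$. We claim that
$$d_j(\Psi_jx,\Psi_jy)-d_b(x,y)\to0$$
uniformly for $x,y\in\Omega_j$ in any bounded set.

For the lower bound, use (b) on a larger fixed ball. A path that leaves this ball is already too long. For the upper bound, approximate the $b$-geodesic by a Euclidean polygon with a bounded number of vertices. By (a), the vertices can be moved into $\Omega_j$ by $O(\ell_j)$. Then apply (c) and (b).

By (a) and (b), $\Omega_j$ is $C\ell_j$-dense and the volume measures converge in total variation on bounded sets. This proves part 1 and the volume statement in part 2.

For the intrinsic flat distance [SW], put $T_j=T\cap\Omega_j$. Map it into $\ell^\infty(\bar T_j)$ by
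$$\iota_0(x)=d_b(x,\cdot),\qquad\iota_1(x)=d_j(\Psi_jx,\Psi_j\,\cdot).$$
These maps preserve the respective distances. Both are $2$-Lipschitz for the Euclidean length metric of $\Omega_j$, and $\sup\|\iota_0-\iota_1\|\to0$. The affine homotopy between them bounds the flat distance of the image currents by
$$C\sup\|\iota_0-\iota_1\|\,\big(|T|_\delta+|\partial T|_\delta+|\partial\Omega_j|_\delta\big)\to0 .$$
Finally, the flat distance from $T_j$ to $T$ in $\mathbb H^n$ is at most $C\ell_j^n$. $\square$

## 7. Proof of Theorem C

**The background.** Let $r_1=\sinh10$. Choose a smooth nondecreasing $\varpi$ that equals $r^n$ for $r\le r_1$ and is constant for large $r$. For small $m>0$ put
$$g_0=\frac{dr^2}{1+r^2-2m\varpi r^{2-n}}+r^2g_{S^{n-1}} .$$
Then $\sigma_{g_0}=2(n-1)m\varpi'r^{1-n}\ge0$ and $E=m\varpi(\infty)$. Inside $\Sigma=S_{r_1}$ the sectional curvature is $-\lambda^2=-(1-2m)$.

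In Fermi coordinates about a diameter, $g_0=g_\perp+\cosh^2(\lambda s)\,dt^2$. Here $s$ is the distance to the axis, and $g_\perp$ has dimension $n-1$ and curvature $-\lambda^2$.

**Shortening the axis.** Let $\chi(s)=\chi_0(j^{-1}\log\log(1/s))$, where $\chi_0$ increases from $0$ to $1$ on $[1,2]$. Then $Q=\chi+\chi'^2$ satisfies
$$\int_0^1Q\,s\log(1/s)\,ds=O(1/j).$$
For a constant $A$, let $\phi(s)\ge0$ solve $-\Delta_\perp\phi=2A^2Q$ on $\{s<1\}$ with $\phi(1)=0$. Then $0\le-s\phi'\le2A^2\int_0^sQ(s')s'\,ds'$. So, as $j\to\infty$, both $\phi$ and $s\phi'$ tend to zero uniformly, and $\phi\to0$ smoothly off the axis. For large $j$, the function $v=A^{-1}\log(1+\phi)$ satisfies
$$-\Delta_\perp v\ge A(Q+v'^2).$$

Fix a cutoff $\eta(t)$ equal to $1$ on $[-8,8]$. Fix a second cutoff $\eta_1$, supported in $\{|t|<9,\ s<\frac12\}$, which near the axis depends only on $t$ and equals $1$ on $\operatorname{supp}\eta$. Set
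$$\alpha=-\eta\chi,\qquad\beta=\frac{\eta_1v-\alpha}{n-2},\qquad g_j=e^{2\beta}g_\perp+e^{2\alpha}\cosh^2(\lambda s)\,dt^2 .$$
The Gauss and Riccati equations for the slices $t=\text{const}$ give
$$e^{2\beta}R_{g_j}=R_{g_0}-2\Delta_\perp(\eta_1v)+O\big(\alpha_s^2+\beta_s^2+s|\alpha_s|+s|\beta_s|+|\beta_{tt}|+\beta_t^2+\alpha_t^2\big).$$
The error term and $|\beta|$ are at most $C\eta_1(Q+v'^2)+o(1)$, with $C$ independent of $A$. For a large fixed $A$ we get $R_{g_j}\ge R_{g_0}-o(1)$. Since $\sigma_{g_0}>0$ where the metric was changed, $g_j$ is admissible for large $j$.

**No minimal hypersurfaces.** The spheres $S_r$ with $r\ge r_1$ are strictly mean convex, so a closed minimal hypersurface would lie inside $\Sigma$. There the level sets of $s$ have mean curvature
$$e^{-\beta}\big(\lambda\tanh\lambda s+(n-2)\lambda\coth\lambda s+\partial_s(\eta_1v)\big)>0,$$
because $s\,\partial_s(\eta_1v)\to0$. The maximum principle, applied where $s$ is largest, excludes such a hypersurface.

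**Failure of convergence.** Take a diagonal sequence with $m\to0$. Then $g_j\to b$ smoothly on compact sets off the axis. Each point of the cylinder $\{s<\frac12,\ |t|<\frac12\}$ is within distance $\frac12+\frac8e+2+o(1)<6$ of $\Sigma$: move to the axis and follow it.

Let $T=\{4<d_b(0,\cdot)<16\}$ be the hyperbolic annulus. Let $G$ be the union of $T$ and this cylinder, with the axis removed. Every compact subset of $G$ eventually lies in $T_j=T_6(\Sigma)\subset(\mathbb R^n,g_j)$. Hence
$$\liminf\operatorname{vol}T_j\ge\operatorname{vol}_bG>\operatorname{vol}_bT .$$

Suppose that $T_j\to T$ in the intrinsic flat sense, and embed each pair isometrically in a common space with flat distance tending to zero. Choose finitely many disjoint small closed balls that almost fill $G$. For each ball, extend its normal coordinates to a map $\pi_i$ on the common space with $(1+o(1))$-Lipschitz components. Let $f_i$ be a cutoff of the distance to its centre, supported in a slightly smaller radius.

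For large $j$ the $f_i$ have disjoint supports, so
$$\sum_iT(f_i\,d\pi_i)\le(1+o(1))\operatorname{vol}_bT .$$
Flat convergence gives the same bound for $\sum_iT_j(f_i\,d\pi_i)$. But the limit of this sum can be made arbitrarily close to $\operatorname{vol}_bG$, a contradiction. $\square$
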